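\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (#2).\ }

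\begin{document}

\title[PL density for hyperK\"ahler manifolds]
{Matrix-valued PL density for type II degenerating hyperK\"ahler manifolds, torus equivariant limits and piecewise cubic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ricci-flat metrics of a type II degeneration of hyperK\"ahler manifolds of dimension $2n$ collapse to a convex polytope in $\R^n$ with metric $\sum V_{ij}dz_idz_j$ and measure $\det V\,dz$. Here $V$ is a concave PL (piecewise linear) function with values in symmetric matrices. It is the Hessian of a piecewise cubic function, and it is the Duistermaat--Heckman class of a torus action on an irreducible central fibre.

The same description holds for all sequences of hyperK\"ahler metrics, algebraic or not, and of McLean metrics, whose periods converge to a type II stratum of the Satake compactification. This extends the theorem of Odaka and Oshima on the PL density of tropical K3 surfaces to all dimensions and deformation types. For generalized Kummer varieties we compute $V$ and find limits which are not flat.
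\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is an invariant of type II degenerations of compact hyperK\"ahler manifolds of complex dimension $2n$. It consists of a convex polytope $P\subset\R^n$ and a PL function $V$ on $P$ of the form
\begin{equation}\label{shape}
V=\nabla^2F,\qquad F=(\text{polynomial of degree}\le3)-\sum_{j=1}^r|\ell_j|^3,
\end{equation}
with finitely many affine functions $\ell_j$. Its definition is algebraic. After a base change, the degeneration has an irreducible central fibre on which an $n$-dimensional torus acts. The moment polytope is $P$, the rational quotient is an abelian variety, and $V(z)$ is the reduced polarization at level $z$.

Our main result is that $(P,V)$ describes the collapse of the Ricci-flat metrics. Up to scaling, their measured Gromov--Hausdorff limit is
\begin{equation}\label{limit}
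\Bigl(P,\ \sum V_{ij}(z)\,dz_idz_j,\ \det V(z)\,dz\Bigr).
\end{equation}
Theorem~\ref{main1} proves this for algebraic degenerations. Theorem~\ref{main2} proves it for an arbitrary sequence of hyperK\"ahler metrics, or of McLean metrics on bases of Lagrangian fibrations, whose periods converge to a point $l$ of a type II boundary stratum. The limit depends only on $l$, and it has the form \eqref{shape}, \eqref{limit} also when $l$ is irrational. Nothing is assumed about the deformation type.

\subsubsection*{History of the problem}
For K3 surfaces, Honda--Sun--Zhang \cite{HSZ} showed that a limit measure on an interval has a concave PL density; examples were glued in \cite{HSVZ}. Odaka \cite[\S4]{Od} and Oshima computed this density from the periods for McLean metrics on $\PP^1$. The same function appears in the work of Alexeev--Brunyate--Engel \cite{ABE}. Later Sun--Zhang \cite{SZ} classified the collapsed limits of K3 surfaces, and Ouyang--Tian \cite{OT} showed that the periods determine them as metric spaces, as conjectured in \cite{OO}.

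In higher dimensions, Koll\'ar--Laza--Sacc\`a--Voisin \cite{KLSV} proved that the dual complex of a type II degeneration has dimension $n$. Odaka--Oshima \cite{OO} conjectured that the metric limits at the corresponding cusps of polarized moduli spaces are closed $n$-balls; this follows from \eqref{limit}. For Calabi--Yau degenerations with a skeleton of intermediate dimension, Y.~Li \cite{Li1,Li2} related the limit potential to an optimal transport problem, in examples and under a hypothesis on bases of sections; see also \cite{LT}.

\subsubsection*{Comparison and Organization}
For $n=1$, Theorem~\ref{main2} contains the continuity of the geometric realization map of \cite[\S4]{Od} along the stratum $\mathcal M_{\rm K3}(d)^\tau$, and its extension to Ricci-flat metrics expected in \cite[\S5]{Od}. Our $V$ and that of \cite{Od} describe the same limits, so they agree up to normalization. We do not treat the additional point $p_{seg}$ of \cite{Od}, and we prove no bound for $r$ in \eqref{shape}.

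Several ideas are borrowed. Irreducible slc limits, and type II surfaces with a $\mathbb G_m$-action, occur in the moduli theory of \cite{ABB,BL}. The slice in \S\ref{polytopes} imitates the one used in \cite{Od} for Weierstrass equations, and the divisors $\D(z)$ there are those of Altmann--Hausen \cite{AH}. The transport problem in \S\ref{measure} is of the kind introduced in \cite{Li1}. The local model of the metric is the generalized Gibbons--Hawking ansatz \cite{PP}, and functions of the shape \eqref{shape} are known in physics as five-dimensional prepotentials \cite{IMS}.

Part 1 constructs the torus action and the pair $(P,V)$. Its statements are algebraic, so they hold over any field $\Bbbk$ abstractly isomorphic to $\C$, such as $\overline{\C(q)}$; in the proofs we take $\Bbbk=\C$. Part 2 determines the limits and ends with an example.

\part{Torus equivariant limits of type II degenerations}

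\section{Models with irreducible central fibre}

\subsection{Preparation}
HyperK\"ahler manifolds are compact and simply connected, with $H^{2,0}$ spanned by a symplectic form $\sigma$. Let $(C,0)$ be a smooth pointed algebraic curve with local parameter $t$, and put $T=\log(1/|t|)$. Let $(X,L)\to C\setminus0$ be a polarized family of hyperK\"ahler manifolds of dimension $2n$. We freely shrink $C$, make finite base changes and replace $L$ by multiples.

There is a minimal dlt model $\X$ with reduced central fibre and $K_\X\sim0$. Its dual complex is the essential skeleton $\Sk$, a compact space of valuations normalized by $v(t)=1$, and it is a pseudomanifold with boundary \cite{NX}. We assume that $X$ is of type II, which by \cite{KLSV} is equivalent to $\dim\Sk=n$. Let $\Sk^\circ$ be the union of the open $n$-cells and of those open $(n-1)$-cells which lie on two $n$-cells. It is a connected $n$-manifold, open and dense in $\Sk$. We normalize $\sigma$ so that $\sigma^n$ generates $\omega_{\X/C}$.

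An \emph{irreducible model} is a flat polarized extension $(\Y,L)$ of $(X,L)$ whose central fibre $Y$ is integral, Gorenstein and semi-log-canonical (slc). By inversion of adjunction, $\ord_Y$ is then a rational point of $\Sk$, and $\sigma^n$ generates $\omega_{\Y/C}$.

Every rational point of $\Sk$ arises in this way. Indeed, after base change it is a component $E$ of some $\X$. A minimal model program for $\X_0-E$ contracts exactly the other components \cite[Theorem 1.8]{Bir}, and we then take the ample model of $L$ \cite{BCHM}. The total space is klt with $K_\Y\sim0$, hence Gorenstein, and $(\Y,Y)$ is log canonical.

\subsection{The torus action}

\begin{Prop}\label{torus}
Let $\Y$ be an irreducible model with $\ord_Y\in\Sk^\circ$. Then $\TT=\Aut^0(Y,L)$ is an $n$-dimensional torus, and $Y$ is equivariantly birational to $A\times\TT$ for an abelian variety $A$. In coordinates $w_1,\dots,w_n$ on $\TT$,
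\begin{equation}\label{sigma}
\sigma|_Y=\sum_i d\log w_i\wedge\eta_i+\beta,
\end{equation}
where the $\eta_i$ form a basis of $H^0(A,\Omega^1)$ and $\beta$ is a rational form on $A$.
\end{Prop}

\begin{proof}
Let $Y^\nu$ be the normalization, $D=\sum D_a$ the conductor and $\iota$ the gluing involution. Outside a subset of codimension two in $Y$, the map $\Y\to C$ is smooth or locally of the form $y_0y_1=t^e$ times a smooth factor. There $\sigma$ is a relative logarithmic form, provided it has no pole along $Y$, and it is nondegenerate because $\sigma^n$ is a generator.

\step{1}{Residues}
We have $\int_{X_t}|\sigma^n|^2\asymp T^n$ by \cite{BJ}. The Fujiki relation then gives
\[
\int_{X_t}\sigma\wedge\bar\sigma\wedge\omega_{FS}^{2n-2}=O(T)
\]
for a Fubini--Study form on any model. The integrand is nonnegative, so $\sigma$ has no pole along $Y$ or along a component of $\X_0$. The neck around a double locus of $\X_0$ has logarithmic length $T$, so the residue of $\sigma$ along that locus is a square integrable $1$-form. Thus it has no pole in codimension one, and it is holomorphic on a resolution \cite{GKKP}. In particular $\sigma$ has no double residues.

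Let $\ord_Y$ lie in the open $r$-cell with stratum $Z$. Writing $\sigma$ in normal crossing coordinates along $Z$, we see that $Y$ is birational to $Z\times\mathbb G_m^r$, with
\[
\sigma|_Y=\sum_{i\le r}d\log y_i\wedge\eta'_i+\beta'.
\]
Here $\beta'$ is a rational form on $Z$, and the $\eta_i'$ are holomorphic on a resolution of $Z$. They are independent because $\sigma|_Y$ is nondegenerate.

If $r=n$, then $Z$ has dimension $n$, Kodaira dimension zero and irregularity at least $n$. So it is birational to an abelian variety $A$ \cite{Kaw}. If $r=n-1$, the boundary of $Z$ consists of two disjoint such strata, and $Z$ is birational to $A\times\PP^1$ by \cite[Proposition 4.37]{Kol}. In both cases the Albanese map $Y\dashrightarrow A$ is dominant with rational $n$-dimensional fibres.

\step{2}{The action on $Y^\nu$}
Since $\sigma$ is log symplectic in codimension one on $(Y^\nu,D)$, it turns $H^0(A,\Omega^1)$ into an $n$-dimensional space of vector fields on $Y^\nu$ tangent to $D$. The field dual to $\eta'_i$ is $y_i\partial/\partial y_i$, which is tangent to the Albanese fibres. Hence the skew pairing $\sigma^{-1}$ on $H^0(A,\Omega^1)$ has a kernel of dimension at least $n-1$, so it vanishes. Therefore all our vector fields are tangent to the fibres.

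Let $\TT$ be the identity component of the subgroup of $\Aut^0(Y^\nu,D)$ acting trivially on $A$. It is a linear group, by the Nishi--Matsumura theorem applied on an equivariant resolution. It contains no $\mathbb G_a$: such a subgroup would preserve $\sigma^n$, which would then have a double pole at infinity on the orbits, contradicting log canonicity. So $\TT$ is a torus of dimension at least $n$ acting faithfully along $n$-dimensional fibres. Thus $\dim\TT=n$ and $Y$ is birational to $A\times\TT$.

Let $M$ and $N$ be the lattices of characters and cocharacters. For $\xi\in N_\C$ let $\eta_\xi$ be the contraction of $\sigma$ with $\xi$. This identifies $N_\C$ with $H^0(A,\Omega^1)$. The form $\beta$ defined by \eqref{sigma} is closed and horizontal, so it comes from $A$.

\step{3}{Pairing of facets}
Linearize $L$ on $Y^\nu$. Let $R=\bigoplus R_{m,k}$ be its section ring, graded by degree $m$ and weight $k\in M$, and let $P\subset M_\R$ be the moment polytope. For a face $P'$ of $P$, the sum $R_{P'}$ of the $R_{m,k}$ with $k\in mP'$ is a normal subring, and also a quotient, of $R$. We have $\dim\Proj R_{P'}\le n+\dim P'$.

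By \eqref{sigma}, the log canonical places of $(Y^\nu,D)$ are the toric valuations of $A\times\TT$. Hence $D_a=\Proj R_{P_a}$ for a facet $P_a$, with primitive inner normal $\xi_a\in N$. In particular $D_a$ is normal, and it is birational to $A\times\mathbb G_m^{n-1}$.

Suppose $\iota(D_a)=D_b$, and define $\gamma_a\in GL(N_\C)$ by $\iota^*\eta_{\gamma_a\xi}=\eta_\xi$. The residue of $\sigma$ along $D_a$ is $\eta_{\xi_a}$, and the residues on the two branches are opposite. So
\begin{equation}\label{opposite}
\gamma_a\xi_a=-\xi_b.
\end{equation}
The Poisson structure $\sigma^{-1}$ of $\Y$ restricts to the double locus, so $\iota$ is a Poisson map. Hence $\iota$ carries the vector field $\xi|_{D_a}$ to $(\gamma_a\xi)|_{D_b}$, and it intertwines the images of $\TT$ in $\Aut D_a$ and $\Aut D_b$. Since $\iota$ preserves $L$, it induces an affine bijection $P_a\to P_b$. This extends to an affine map $\varphi_a$ of $M_\C$ whose linear part is contragredient to $\gamma_a$. We have $\varphi_b=\varphi_a^{-1}$.

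Call $a$ a \emph{mirror} if $\varphi_a$ fixes $P_a$ pointwise. By \eqref{opposite}, this holds if and only if $b=a$ and $\varphi_a$ is a reflection.

\step{4}{Every $a$ is a mirror}
Cut $\Y$ by $2n-2$ general hyperplanes. We get a normal family of surfaces whose nearby fibres are simply connected, by the Lefschetz theorem. Its central fibre $S$ is integral. It is also simply connected: $\pi_1(S)$ is a quotient of the fundamental group of a punctured neighbourhood, which is generated by a loop around a smooth point of $S$.

Put $\varphi'_a=1$ for mirrors and $\varphi'_a=\varphi_a$ otherwise. Regard $\mathrm{Aff}(M_\C)$ as a discrete group, and glue the trivial principal bundle on the connected surface $S^\nu$ along $D_a$ by $\varphi_a'$. We claim that the result is a covering space of $S$. It is then trivial, so all $\varphi'_a=1$, and every $a$ is a mirror.

The non-normal points of a Gorenstein slc surface are normal crossings, pinch points and degenerate cusps \cite[Theorem 4.21]{KSB}. At normal crossings there is nothing to check.

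At a pinch point we must show that $a$ is a mirror. Here $\iota$ fixes pointwise a prime divisor $\Xi\subset D_a$, at whose generic point the residue of $\sigma^n$ is regular and nonzero. By \eqref{opposite}, $\eta_{\xi_a}$ restricts to zero on $\Xi$. So $\Xi$ does not dominate $A$, and therefore it is $\TT$-invariant. An element of $\TT$ fixing $\Xi$ pointwise preserves the volume form, so it acts trivially on the normal direction and hence on $D_a$. Apply this to $\iota\lambda\iota\lambda^{-1}$ for $\lambda\in\TT$. We find that $\iota$ commutes with $\TT$ on $D_a$. Thus $\varphi_a|_{P_a}$ is a translation preserving $P_a$, and so it is the identity.

A degenerate cusp has preimages $y_1,\dots,y_s\in S^\nu$. Each lies on two branches of $D$, and these are glued cyclically. We must show that the product of the $\varphi'_a$ around the cycle is $1$. As the $D_a$ are normal, each $y_j$ is a general point of some $Z_j=D_a\cap D_{a'}=\Proj R_{P_a\cap P_{a'}}$, where $P_a\cap P_{a'}$ has codimension two. As a divisor on $D_a$ or $D_{a'}$, the variety $Z_j$ is toric, so it dominates $A$. Composing $\iota$ around the cycle gives an automorphism of $Z_1$ over $Y$ which fixes a general point, so it is the identity. Hence the product of the $\gamma_a$ is $1$. The product of the $\varphi_a$ is then a translation preserving a face, so it is $1$ as well. If no mirror occurs in the cycle, we are done.

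Otherwise consider the flags $(Z_j,a)$ met by the cycle. They form a connected graph, in which each flag has one edge changing $a$ and one edge applying $\iota$. A mirror gives a loop. So the graph is a segment with a loop at each end, and the cycle runs back and forth along it, say $e$ times. The relation just proved reads $(\varphi\tilde\varphi)^e=1$, where the involutions $\varphi,\tilde\varphi$ are conjugates of the maps $\varphi_a$ at the two ends. If both ends are mirrors, the product of the $\varphi'_a$ is clearly $1$. If only $\varphi$ comes from a mirror, the product is $\tilde\varphi^e$. For odd $e$, the involution $\tilde\varphi$ would be conjugate to the reflection $\varphi$, and would come from a mirror too. So $e$ is even and the product is $1$. This proves the claim.

\step{5}{Descent}
Since $Y$ is $S_2$ and nodal in codimension one, its section ring consists of those elements of $R$ whose restrictions to the $D_a$ are invariant under the gluing. By Step 4 the gluing preserves every weight space. Hence $\TT$ acts on $(Y,L)$. Conversely, the connected linear group $\Aut^0(Y,L)$ acts on $(Y^\nu,D)$ and acts trivially on $A$, so it equals $\TT$.
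\end{proof}

\section{The two polytopes}\label{polytopes}

Fix $\Y$ as in Proposition~\ref{torus}, with $L$ sufficiently ample. Embed $Y$ by $|L|$ in a projective space $\PP$ with coordinates $\theta_j$ of weights $k_j\in M$. We normalize $k_0=0$, and we put $\theta_0=1$ when we regard sections as functions.

\subsection{The skeleton}
In each degree choose monomials $\theta^\alpha$, of weights $k_\alpha$, which form a basis of the sections on $Y$. They also form a basis on $X$.

\begin{Prop}\label{skeleton}
There are an embedding $\Y\subset\PP\times C$, a rational convex polytope $Q\subset N_\R$ with $0\in\inte Q$, and a homeomorphism $Q\to\Sk$, $x\mapsto v_x$, such that
\begin{equation}\label{val}
v_x\Bigl(\sum c_\alpha(t)\theta^\alpha\Bigr)=\min_\alpha\bigl(\ord c_\alpha-\langle k_\alpha,x\rangle\bigr).
\end{equation}
The image of $\inte Q$ contains $\Sk^\circ$. For rational $x\in\inte Q$, the translated family $t^xX\subset\PP$ has flat limit $Y$, and this model defines $v_x$.
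\end{Prop}

\begin{proof}
Take a Pl\"ucker embedding of the Hilbert scheme. The $\TT$-fixed point $h_0=[Y]$ is the origin of an affine chart on which $\TT$ acts linearly. Let $\Sigma$ be an invariant linear complement to the tangent space of the $PGL$-orbit of $h_0$. After an \'etale base change we can choose the embedding of $\Y$ so that its Hilbert point $h(t)$ lies in $\Sigma$. Let $h_j(t)$ be its nonzero coordinates in an eigenbasis, with weights $\alpha_j$. Put
\[
Q=\{x\in N_\R\mid \ord h_j+\langle\alpha_j,x\rangle\ge0\text{ for all }j\}.
\]
For rational $x\in Q$, the limit $h_x=\lim_{t\to0}t^xh(t)\in\Sigma$ exists and defines a scheme $Y_x$. If $x\in\inte Q$, then $h_x=h_0$.

If $x\in\partial Q$, then $h_x\ne h_0$ and $\lambda^{-x}h_x\to h_0$ as $\lambda\to0$. So $Y_x$ degenerates to $Y$. It is therefore integral, Gorenstein and slc, and the $\theta^\alpha$ form a basis on it. As $h_0$ is isolated in the intersection of its orbit with $\Sigma$, the point $h_x$ lies in a different orbit, which has $h_0$ in its boundary. Hence $\dim\Aut(Y_x,L)<n$.

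In both cases $v_x=\ord_{Y_x}$ lies in $\Sk$ and satisfies \eqref{val}. This formula extends $x\mapsto v_x$ to a continuous injection $Q\to\Sk$. Since $x$ is read off from the numbers $v_x(\theta_j)$ and $\Sk$ is compact, $Q$ is bounded. By Proposition~\ref{torus}, rational points of $\partial Q$ map outside the open set $\Sk^\circ$, hence so does all of $\partial Q$. By invariance of domain, the image of $Q$ meets $\Sk^\circ$ in a nonempty open and closed subset. So the image contains $\Sk^\circ$, and it equals $\Sk$.
\end{proof}

\subsection{The PL function}
Take for $w_1,\dots,w_n$ Laurent monomials in the $\theta_j$ whose weights form a basis of $M$. For an invariant prime divisor $E\subset Y^\nu$ write
\[
\ord_E(\theta_0^mw^k)=mb_E+\langle k,\xi_E\rangle.
\]
Suppose $E\not\subset D$. Then $\ord_E$ is not toric, so it restricts on $\Bbbk(A)$ to $e\cdot\ord_H$ for a divisor $H$ over $A$ and an integer $e\ge1$. By \eqref{sigma}, the log discrepancy $1$ of $E$ is $e$ times that of $H$. Hence $e=1$, and $H$ is a divisor on $A$ itself. We write $E\mapsto H$ and put
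\begin{equation}\label{divisor}
\D(z)=\sum_Hc_H(z)H,\qquad c_H(z)=\min_{E\mapsto H}\bigl(b_E+\langle z,\xi_E\rangle\bigr).
\end{equation}
Since $Y^\nu$ is normal,
\begin{equation}\label{pieces}
R_{m,k}=H^0\bigl(A,m\D(k/m)\bigr)\,\theta_0^mw^k\qquad(k\in mP).
\end{equation}
Every prime divisor $H\subset A$ receives some $E$, as otherwise some $R_{m,k}$ would be infinite dimensional. The functions $c_H$ are concave and PL, and almost all of them vanish.

At rational points of $P$ a multiple of $\D(z)$ has sections, so $\D(z)$ is nef on $P$. Summing \eqref{pieces} over $k$ and using Riemann--Roch on $A$ gives the Duistermaat--Heckman formula
\begin{equation}\label{DH}
\int_P\frac{\D(z)^n}{n!}\,dz=\frac{L^{2n}}{(2n)!}.
\end{equation}
So $\D(z)$ is ample somewhere, and by concavity it is ample on $\inte P$. For $k/m\in\inte P$, the elements of $R_{m,k}$ vanish on $D$. They are therefore restrictions of polynomials in $\theta$ of degree $m$ and weight $k$.

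\begin{Def}\label{Vdef}
Let $\Bbbk=\C$, and let $\omega_z$ be the translation invariant form on $A$ in the class $2\pi\D(z)$. Define a Hermitian matrix $V(z)$ by
\[
\omega_z=\frac{\ii}2\sum V_{ij}(z)\,\eta_i\wedge\bar\eta_j.
\]
\end{Def}

Thus $V$ is concave and PL, and $\det V$ is a constant multiple of $\D^n$. That $V$ is real, and is a Hessian, will be deduced from the metrics.

\part{Application to collapsing hyperK\"ahler metrics}

\section{Limit metric and measure along type II degeneration}\label{measure}

\subsection{PL data}

\begin{Def}
A \emph{PL datum} is an $n$-dimensional compact convex polytope $P\subset\R^n$ with a function $V$ of the form \eqref{shape}, positive definite on $\inte P$. Its \emph{realization} is $(P,d_P,\nu)$. Here $d_P$ is the length distance of $\sum V_{ij}dz_idz_j$, and $\nu$ is the probability measure proportional to $\det V\,dz$. For a subpolytope $P'$, the distance $d_{P'}$ is defined using paths in $P'$.
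\end{Def}

The map $\nabla F$ is injective on $P$. Otherwise $V\xi=0$ along a segment of direction $\xi$ in a closed chamber on which $F$ is a polynomial. Then $F'''(\xi,\xi,\cdot)=0$ there, so $V(\xi,\xi)$ vanishes on the whole chamber, which is absurd. Since $V$ is bounded,
\[
c|\nabla F(z)-\nabla F(z')|\le d_P(z,z')\le C|z-z'|.
\]
Thus $d_P$ is a distance and induces the usual topology of $P$.

\begin{Lem}\label{cubic}
Let $V=\sum c_Hh_H$ be a finite sum, with concave PL functions $c_H$ on $P$ and nonzero semipositive Hermitian matrices $h_H$. If $V$ is the Hessian of a real function $F$, then $F$ has the form \eqref{shape}.
\end{Lem}

\begin{proof}
The function $F$ is $C^2$ and piecewise cubic. So across a wall with normal $\xi$, the tensor $F'''$ jumps by a multiple of $\xi^{\otimes3}$. If the slope of $c_H$ drops by $e_H\ge0$ there, then $\sum e_Hh_H$ is a multiple of $\xi\otimes\xi$. Hence so is each $h_H$ with $e_H>0$. Thus a given $c_H$ bends only along walls with one normal $\xi$, determined by $h_H$. It is then an affine function minus a positive combination of functions $|\langle z,\xi\rangle-\mathrm{const}|$. Integrating twice gives \eqref{shape}.
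\end{proof}

\subsection{Statement}
Let $\omega\in2\pi c_1(L)$ be the Ricci-flat form on a fibre, with distance $d$ and volume probability measure $\mu$. We consider sequences of fibres of two kinds.

\smallskip
\noindent(I) $\Bbbk=\C$ and $t\to0$.

\smallskip
\noindent(II) $\Bbbk$ is the algebraic closure of the function field of a complex curve with local parameter $q$. After taking a root of $q$, the coefficients of all data of Part 1 are meromorphic in $q$ and $t/q^C$ for some $C$. For small $q\ne0$ they specialize to the data of a family over $\C$, with the same $P$, $Q$ and $\D^n$. We take fibres $X_{q,t}$ with $q\to0$ and $\log|q|=o(T)$. We assume that
\begin{equation}\label{mass}
\int_{X_{q,t}}|\sigma^n|^2=(1+o(1))\,m(q)\,T^n
\end{equation}
for some function $m(q)$, both along the sequence and as $t\to0$ with $q$ fixed.

\smallskip
Case (II) will be needed in \S\ref{satake}.

\begin{Thm}\label{main1}
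In case {\rm(I)}, the pair $(P,V)$ of Definition~\ref{Vdef} is a PL datum. After multiplying $\sigma$ by a constant, we have $V=\nabla^2F$ with $\nabla F(P)=Q$, and
\[
(X_t,\,T^{-1/2}d,\,\mu)\longrightarrow(P,d_P,\nu)
\]
in the measured Gromov--Hausdorff sense. In case {\rm(II)}, this limit is the same for all small fixed $q\neq0$, and it is also the limit along the sequence.

Moreover, if $P'\subset\inte P$ is a rational polytope with $\nu(P')>1-\delta>1/2$, then
\begin{equation}\label{inner}
\iint_{P'\times P'}(d_{P'}-d_P)\,d\nu\,d\nu\le C_n\sqrt\delta\,\diam P.
\end{equation}
\end{Thm}

We use the following standard criterion. Suppose there are maps $z$ from a sequence of uniformly doubling spaces of bounded diameter to $(P,d_P,\nu)$, such that $z_*\mu\to\nu$ and $d-z^*d_P\to0$ in $\mu\otimes\mu$-measure. Then the spaces converge to $(P,d_P,\nu)$ in the measured Gromov--Hausdorff sense \cite{GMS}. We also need a comparison lemma.

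\begin{Lem}\label{compare}
Let $\omega'$ be a continuous semipositive $(1,1)$-form on a compact Ricci-flat K\"ahler manifold $(X,\omega)$ of dimension $2n$. Let $\kappa_j$ be its eigenvalues and $d'$ its length pseudodistance. Suppose that $\delta<1/2$, that $\int\sum\kappa_j\,d\mu\le2n+\delta$, and that $\prod\kappa_j\ge1-\delta$ on a set of measure at least $1-\delta$. Then
\[
\int\sum_j(\sqrt{\kappa_j}-1)^2d\mu\le C_n\delta,\qquad
\iint(d'-d)_+\,d\mu\,d\mu\le C_n\sqrt\delta\,\diam X.
\]
\end{Lem}

\begin{proof}
For the first inequality use $(\sqrt\kappa-1)^2\le\kappa-1-\log\kappa$ on the given set, and $(\sqrt\kappa-1)^2\le\kappa+1$ elsewhere. For the second, $d'-d$ is at most the integral of $(\max_j\sqrt{\kappa_j}-1)_+$ along a minimizing geodesic of $\omega$. By the segment inequality \cite{CC}, the mean over pairs of points of such an integral is at most $C_n\diam X$ times the mean of the integrand.
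\end{proof}

\subsection{Proof of Theorem~\ref{main1}}
We treat both cases together. Put $T_0=1$ in case (I) and $T_0=\log(1/|q|)$ in case (II). Put $T_1=\sqrt{T_0T}$, so that $T_0\ll T_1\ll T$.

\step{1}{The generic region}
Choose a semi-invariant polynomial $\Theta$, divisible by all $\theta_j$ and nonzero on $Y$. The functions $w_i$ split $\Omega=\{\Theta\ne0\}\subset\PP$ as $\Omega_0\times\TT$. For suitable $\Theta$ we have $Y\cap\Omega=A^\circ\times\TT$, where $A^\circ\subset A$ is open and disjoint from the supports of the $\D(z)$. We may also assume that $\Omega_0$ has \'etale coordinates $(a_i,G_j)$ with $A^\circ=\{G_j=0\}$.

Put $x=T^{-1}\log|w|\in N_\R$. By \eqref{val}, a regular function on $X\cap\Omega$ is a finite sum
\[
f=\sum c_\alpha(t)w^{k_\alpha}f_\alpha,\qquad f_\alpha\in\mathcal O(\Omega_0),\qquad v_x(f)=\min(\ord c_\alpha-\langle k_\alpha,x\rangle).
\]
Suppose $v_x(f)\ge0$ on $Q$. Then each of these affine functions is either identically zero or positive on $\inte Q$. In the latter case $c_\alpha w^{k_\alpha}=O(e^{-cT})$ for $x$ in a compact convex set $Q'\subset\inte Q$. We apply this to the $G_j$, for which only terms of the latter kind occur. We also apply it to the Poisson brackets of the functions $a_i$ and $\log w_i$.

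Fix a projective embedding of $A$, and let $\omega_A$ be the flat form in its class. Let $U\subset A$ be the set of points at Fubini--Study distance at least $e^{-T_1}$ from $A\setminus A^\circ$. By the \L ojasiewicz inequality, any fixed continuous semialgebraic function of $q$ and of a point of $A^\circ$ is at most $e^{O(T_1)}$ on $U$. So the implicit function theorem solves the perturbed equations $G_j=O(e^{-cT})$. The solution is a graph $\G$ over $U\times\{w\mid x\in Q'\}$, which is $O(e^{-cT})$-close to $Y$ in $C^2$ with respect to $\omega_A$ and the coordinates $\log w$. The graph lies in $X$ when $q$ is fixed, $w$ is near $1$ and $t$ is small, hence everywhere by analytic continuation. On $\G$ the form $\sigma$ differs from \eqref{sigma} by $O(e^{-cT})$.

We need two facts on $A$. First, $\diam(A,\omega_A)=O(\sqrt{T_0})$, by the logarithmic growth of periods. Second, with probability tending to $1$, the shortest flat segment between two random points of $A$ lies in $U$. To see this, note that $\omega_A$ is the average of the translates of the Fubini--Study form. By the \L ojasiewicz inequality the two forms agree up to a factor $e^{O(T_0)}$. So the $2s$-neighbourhood of $A\setminus A^\circ$ has measure at most $e^{O(T_0)}s^2$. A segment meeting the $s$-neighbourhood spends a fraction at least $e^{-O(T_0)}s$ of its time in the $2s$-neighbourhood. This has probability at most $e^{O(T_0)}s$, and we take $s=e^{-T_1}$.

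Let $\mu_0$ be the normalized Haar measure on $A\times\{w\mid x\in Q\}$. We claim that
\begin{equation}\label{haar}
\mu=(1+o(1))\,\mu_0\quad\text{uniformly on }\G.
\end{equation}
By the estimate for $\sigma$, we need only show that $\int|\sigma^n|^2$ is asymptotic to the corresponding integral of \eqref{sigma} over $A\times\{x\in Q\}$.

Consider case (I). By the local computation in \cite{BJ}, $\mu$ concentrates near general points of the minimal strata of $\X_0$. There it is asymptotically the product of a measure on the stratum, Haar measure on the arguments, and Lebesgue measure on the $n$-cell. Hence the limit law of $x$ is carried by $\inte Q$. Also, $\log|f|$ is bounded in probability for every rational function $f$ whose valuation vanishes on $\Sk$. Apply this to $\theta_j$ and $\Theta$, divided by the appropriate monomials in $w$. With probability close to $1$, the $\Omega_0$-component of a point lies in a fixed compact set and $x$ lies in a fixed $Q'$. Such a point is on $\G$. This proves the claim in case (I). In case (II), it identifies $m(q)$, and the claim follows from \eqref{mass}.

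\step{2}{Potentials with flat reduction}
Write $dd^c=2\ii\partial\bar\partial$. Let $z\in\inte P$ be rational, and write $m\D(z)=2H_0$ with $H_0$ very ample. Take a basis $f_\alpha$ of its sections. For $a\in A$, the theorem of the square identifies the products $f_\alpha(\cdot+a)f_\beta(\cdot-a)$ with sections of $2H_0$, up to a common scalar. They have no common zero. By \eqref{pieces}, lift them to combinations of the basis monomials of degree $m$ and weight $mz$, and scale the total coefficient vector to have norm $1$. Let $S_a(\theta)$ be the sum of the squared moduli of these polynomials. Put
\[
\psi_z=\frac1{2m}\int_A\log\bigl(S_a(\theta)+\varkappa|\theta|^{2m}\bigr)\,da,
\]
where $da$ is the Haar probability measure. The number $\varkappa>0$ is chosen for each fibre so small that it is negligible on $\G$.

The function $\psi_z$ is a smooth plurisubharmonic potential for $\mathcal O(1)$. As $S_a$ is semialgebraic in all variables, Step 1 gives
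\begin{equation}\label{psi}
\psi_z=\langle z,\log|w|\rangle+u_z+O(e^{-cT})\quad\text{in }C^2(\G).
\end{equation}
Here $u_z$ is a function on $A$ which is $O(T_1)$ on $U$. Because we averaged over translations, $dd^cu_z=\omega_z-2\pi[\D(z)]$. The Laplacian of $u_z$ therefore has bounded mass. Integrating it against a truncation of $u_z$ gives
\begin{equation}\label{gradient}
\int_U|du_z|^2_{\omega_A}\,da=O(T_1)=o(T).
\end{equation}

\step{3}{Comparison forms}
Let $P'\subset\inte P$ be a rational polytope. Choose a triangulation with rational vertices $z_j$, on whose simplices $\D$ is affine. Choose it so that its $n$-simplices are exactly the domains of linearity of a convex PL function $\chi$. Let $f$ be a $C^2$ function near $P'$ with positive definite Hessian, and let $\epsilon>0$. Put
\[
\phi=\max_\lambda\Bigl\{\sum_j\lambda_j\bigl(\psi_{z_j}-\epsilon T\chi(z_j)-\log\lambda_j\bigr)-Tf\Bigl(\sum_j\lambda_jz_j\Bigr)\Bigr\},
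\]
where $\lambda$ runs over probability vectors. The maximizer is unique, has positive entries, and is a $C^1$ function of the point. So $z'=\sum\lambda_jz_j$ is a $C^1$ map from the whole fibre to $P'$, and $\phi$ is a $C^2$ potential for $L$.

Let $B$ be the Hessian of $Tf(\sum\lambda_jz_j)+\sum\lambda_j\log\lambda_j$ on the probability simplex. Differentiating the Legendre transform gives
\begin{equation}\label{legendre}
\omega':=dd^c\phi=\sum_j\lambda_j\,dd^c\psi_{z_j}+2\ii\,B(\partial\lambda,\bar\partial\lambda).
\end{equation}
So $\omega'$ is semipositive and cohomologous to $\omega$, and its metric satisfies
\begin{equation}\label{lipschitz}
g'\ge T\sum f_{ij}(z')\,dz'_idz'_j\quad\text{everywhere}.
\end{equation}

Let $\Delta$ be an $n$-simplex. Consider the points of $\G$ with $x=\nabla(f+\epsilon\chi)(z)$ for $z$ in a compact subset of $\inte\Delta$. There $\psi_{z_j}/T-\langle z_j,x\rangle\to0$ uniformly. So $\lambda$ converges uniformly to the barycentric coordinates of $z$ in $\Delta$, which give the unique maximizer of the limit problem. The last term of \eqref{legendre} equals $2\ii B^{-1}(\partial\psi,\bar\partial\psi)$, and
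\[
B^{-1}(y,y)=\sup_{\dot\lambda}\bigl(2\dot\lambda\cdot y-B(\dot\lambda,\dot\lambda)\bigr).
\]
Restrict $\dot\lambda$ to vectors supported on the vertices of $\Delta$, where $B=T\nabla^2f+O(1)$. With \eqref{psi} we obtain
\begin{equation}\label{lower}
\omega'\ge(1-o(1))\,\omega_\Delta,\qquad
\omega_\Delta=\omega_z+\frac{\ii}{2T}\sum f^{ij}(z)\,\vartheta_i\wedge\bar\vartheta_j.
\end{equation}
Here $(f^{ij})$ is the inverse Hessian and $\vartheta=d\log w+2\partial u^\Delta$, where $u^\Delta$ is the gradient of the affine function on $\Delta$ with values $u_{z_j}$ at the vertices. The volume form $\omega_\Delta^{2n}$ does not depend on $u^\Delta$.

As a first application, let $P'$ be a single simplex, let $\chi=0$, and let $f$ be a quadratic function with $\nabla f(\inte P')\supset Q$. Then on all of $\G$ we have $\omega'\ge c\,\omega_0$, where $\omega_0=\omega_A+T^{-1}\ii\sum\vartheta_i\wedge\bar\vartheta_i$. The integral $\int\omega\wedge\omega'^{2n-1}$ is a constant, so
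\begin{equation}\label{trace}
\int_\G\operatorname{tr}_{\omega_0}\omega\,d\mu_0\le C.
\end{equation}

\step{4}{The Ricci-flat metric in measure}
Let $\nu$ be the probability measure on $P$ proportional to $\D(z)^ndz$. Let $\nabla F$ be the optimal transport map from $\nu$ to the normalized Lebesgue measure on $Q$. The $n$-th root of the density of $\nu$ is concave. So halving an ellipsoid centred in $P$ divides its measure by at most $4^n$. For such doubling measures on bounded convex domains, the optimal map and its inverse are continuous up to the boundary \cite{JS}. Thus $F$ is a strictly convex solution of $\det\nabla^2F=c\,\D^n$. It is $C^2$ on $\inte P$ by \cite{Caf}. Define $z=(\nabla F)^{-1}(x)$ where $x\in Q$, and extend $z$ arbitrarily to a map from the fibre to $P$. By \eqref{haar}, $z_*\mu\to\nu$.

Apply Step 3 with $f=F$, with $\nu(P')>1-\delta$ and with small $\epsilon$. By the equation for $F$, the form $\omega_\Delta^{2n}$ is a constant multiple of $\mu_0$. The constant is
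\[
(2\pi)^{2n}(2n)!\int_P\frac{\D^n}{n!}\,dz=\int\omega^{2n}
\]
by \eqref{DH}. So $\omega_\Delta^{2n}=(1+o(1))\,\omega^{2n}$ by \eqref{haar}. The sets $\nabla(F+\epsilon\chi)(\inte\Delta)$ are disjoint translates of the sets $\nabla F(\inte\Delta)$. Hence \eqref{lower} holds on a set $W$ of measure at least $1-\delta$, and Lemma~\ref{compare} applies to $\omega'$.

At points of $W$ where $\omega'$ is close to $\omega$, so is $\omega_\Delta$, by \eqref{lower} and the equality of volume forms. By \eqref{gradient} we may replace $\vartheta$ by $d\log w$. Letting $\epsilon\to0$ and then $\delta\to0$, we conclude that
\begin{equation}\label{model}
\omega\sim\omega_z+\frac{\ii}{2T}\sum F^{ij}(z)\,d\log w_i\wedge d\log\bar w_j,
\end{equation}
in the sense that all eigenvalues of one side with respect to the other tend to $1$ in measure.

\step{5}{$V$ is the Hessian of $F$}
Consider case (I). The form $\sigma$ is parallel and the holonomy is irreducible. So contraction with $\sigma$ is a constant multiple of an isometry from $(1,0)$-vectors to $(1,0)$-forms. Use the coframe consisting of the $\eta_i$ and the $e_i=T^{-1/2}d\log w_i$. In it, $T^{-1/2}\sigma$ tends in measure to $\sum e_i\wedge\eta_i$. By \eqref{model}, the metric tends to the block diagonal matrix with blocks $V$ and $(\nabla^2F)^{-1}$.

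The vectors dual to the $e_i$ thus have Gram matrix $(\nabla^2F)^{-1}$ in the limit. Their images $\eta_i$ have Gram matrix $V^{-1}$, up to transposition. It follows that $V=\kappa\nabla^2F$ for a constant $\kappa>0$. Multiplying $\sigma$ by $\sqrt\kappa$ makes $\kappa=1$. By Lemma~\ref{cubic}, $(P,V)$ is a PL datum. In case (II), $F$ depends only on $P$, $Q$ and $\D^n$, so it does not depend on $q$.

\step{6}{Distances}
Let $\gamma(s)$, $0\le s\le1$, be a smooth path in $\inte Q$. Take two independent random points of $A\times\TT$ whose $x$-coordinates $x_0,x_1$ lie in fixed small balls around $\gamma(0),\gamma(1)$. Join them in two legs. First move only $x$, along
\[
\gamma(s)+(1-s)(x_0-\gamma(0))+s(x_1-\gamma(1)).
\]
Then follow a shortest flat segment in $A\times(S^1)^n$. At every time, the law of the moving point has bounded density with respect to $\mu_0$. By Step 1 the path lies in $\G$ with probability tending to $1$, and we restrict to this event.

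On the first leg the $\omega_0$-speed is $O(\sqrt T)$. So the $\omega$-speed divided by $\sqrt T$ is bounded in $L^2$, by \eqref{trace}. By \eqref{model} it converges in measure, hence in $L^1$, to the speed for $\sum F^{ij}dx_idx_j=\sum F_{ij}dz_idz_j$. On the second leg the $\omega_0$-speed has $L^2$-norm $O(\sqrt{T_0})$, by \eqref{gradient}. By \eqref{trace} and the Cauchy--Schwarz inequality, its expected $\omega$-length is $o(\sqrt T)$. Therefore
\begin{equation}\label{upper}
(T^{-1/2}d-z^*d_P)_+\to0\quad\text{in measure}.
\end{equation}
In particular some ball of radius $O(\sqrt T)$ has measure tending to $1$. By Bishop--Gromov, the diameter of the fibre is $O(\sqrt T)$.

In the other direction, \eqref{lipschitz} and Lemma~\ref{compare} give
\begin{equation}\label{lowerdist}
\iint\bigl(z'^*d_{P'}-T^{-1/2}d\bigr)_+\,d\mu\,d\mu\le C_n\sqrt\delta\;T^{-1/2}\diam X_t.
\end{equation}
On $W$ the maps $z'$ and $z$ are as close as we like when $\epsilon$ is small, and $d_{P'}\ge d_P$. Letting $\delta\to0$ and using \eqref{upper}, we get $T^{-1/2}d-z^*d_P\to0$ in measure. This proves the convergence. Finally, keep $P'$ fixed in \eqref{lowerdist}, pass to the limit, let $\epsilon\to0$, and let the compact subsets exhaust the simplices. This gives \eqref{inner}.\qed

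\section{Limit determination via Satake compactification}\label{satake}

Fix a connected component of the Teichm\"uller space of a hyperK\"ahler manifold of dimension $2n$. Let $\Lambda$ be its Beauville--Bogomolov lattice. The monodromy group $\Gamma$ has finite index in $O(\Lambda)$ \cite{Ver}. Let $\Gr$ be the symmetric space of positive $3$-planes in $\Lambda_\R$. By \cite{AV15}, the period map identifies hyperK\"ahler metrics, up to scale and isotopy, with the open dense set $\Gr^\circ$ of planes orthogonal to no MBM class. (The MBM classes are the negative classes whose orthogonal hyperplanes cut out the K\"ahler cones.) For $\Pi\in\Gr^\circ$ let $\tilde\Phi(\Pi)$ be the corresponding metric measure space. In this section all spaces are rescaled to diameter $1$ and mass $1$.

Let $p=\langle e_1,e_2\rangle\subset\Lambda_\Q$ be an isotropic plane. Let $\mathbb H_p$ be the hyperbolic space of positive lines in $(p^\perp/p)_\R$. We say that $\Pi_i$ \emph{converges to} $l\in\mathbb H_p$ if the orthogonal projections of $e_1,e_2$ to $\Pi_i$ have lengths tending to $0$, and the image of $\Pi_i\cap p^\perp$ in $(p^\perp/p)_\R$ tends to $l$. We use the same definition for positive $2$-planes in $e_1^\perp$. Modulo $\Gamma$, this is convergence to a point of the Satake stratum which, for K3 surfaces, is denoted $\mathcal M_{\rm K3}(d)^\tau$ in \cite{Od}.

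\begin{Thm}\label{main2}
For every $l\in\mathbb H_p$ there is a PL datum $(P_l,V_l)$ whose realization $\tilde\Phi(l)$ has the following properties in the measured Gromov--Hausdorff topology.
\begin{enumerate}
\item $\tilde\Phi(l)$ depends continuously on $l$.
\item If $\Pi_i\in\Gr^\circ$ converges to $l$, then $\tilde\Phi(\Pi_i)\to\tilde\Phi(l)$.
\item Let $X_i\to\PP^n$ be Lagrangian fibrations of marked projective manifolds in our component, with the pullback of $\mathcal O(1)$ proportional to $e_1$. If the planes $\langle\operatorname{Re}\sigma_i,\im\sigma_i\rangle$ converge to $l$, then the bases, with their McLean metrics and volume measures, converge to $\tilde\Phi(l)$.
\end{enumerate}
\end{Thm}

\begin{proof}
\step{1}{$\tilde\Phi$ is uniformly continuous on $\Gr^\circ$}
Let the distance between $\Pi_i$ and $\Pi_i'$ tend to $0$. As $\tilde\Phi$ is continuous, we may perturb both planes to be very general. Replacing one basis vector at a time, we reduce to the case where they share a $2$-plane orthogonal to no nonzero rational vector. The manifold with that period has K\"ahler cone equal to its positive cone. So the two metrics are Ricci-flat K\"ahler forms $\omega,\omega'$ on the same complex manifold.

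Scale them to have equal volume, hence equal volume forms. By the Fujiki relation,
\[
\int\operatorname{tr}_\omega\omega'\,d\mu=2n\,\frac{(\omega,\omega')}{(\omega,\omega)}\to2n.
\]
Apply Lemma~\ref{compare} in both directions. The mean distance is comparable to the diameter by Bishop--Gromov, so the two diameters are comparable, and $(d-d')/\diam\to0$ in measure. Hence $\tilde\Phi(\Pi_i)$ and $\tilde\Phi(\Pi'_i)$ have the same limits.

\step{2}{Reduction to two parameters}
Write $\Lambda_\Q=(p\oplus p^*)\perp\Lambda_0$, where $p^*$ is isotropic with basis $f_1,f_2$ dual to $e_1,e_2$. For $\tau,\rho$ in the upper half plane, let $\Pi_{\tau,\rho}$ be spanned by the real and imaginary parts of
\[
\varpi=f_1+\tau f_2+\rho e_2-\tau\rho e_1,\qquad(\varpi,\bar\varpi)=4\im\tau\im\rho.
\]
Let $\Pi_i\to l$. We can write $\Pi_i=u_i(\Pi_{\tau_i,\rho_i}\oplus l_i)$, where $l_i\to l$ and $u_i$ lies in the unipotent radical of the stabilizer of $p$. Acting by $\Gamma$, passing to a subsequence and changing the basis of $p$, we may assume that $u_i$ is bounded and that $\tau_i$ lies in the standard fundamental domain.

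The projection of $e_2$ has square length $|\tau_i|^2/(2\im\tau_i\im\rho_i)$. Hence
\begin{equation}\label{ratio}
\im\rho_i/\im\tau_i\to\infty.
\end{equation}
Also $\log u_i=e_1\wedge b_1+e_2\wedge b_2+c\,e_1\wedge e_2$, with bounded $b_1,b_2\in\Lambda_{0,\R}$ and bounded $c$. It tends to zero in the Euclidean norm defined by $\Pi_{\tau_i,\rho_i}\oplus l_i$. So the distance from $\Pi_i$ to $\Pi_{\tau_i,\rho_i}\oplus l$ tends to $0$. We may further perturb $(\tau_i,\rho_i)$ to be very general.

\step{3}{Generic rational $l$}
Suppose that $l$ is rational and orthogonal to no MBM class in $\Lambda_0$. For very general $(\tau,\rho)$, the plane $\Pi_{\tau,\rho}\oplus l$ is the period of a manifold polarized by a class in $l$. The polarized moduli space is Zariski open in its arithmetic period space \cite{Ver,Mar}. So these manifolds form an algebraic family over a finite cover of a Zariski open subset of a product of two modular curves. For fixed general $\tau$, it has a type II degeneration at $\im\rho=\infty$, since the logarithm of the monodromy is a multiple of $e_1\wedge e_2$.

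Apply Part 1 over the algebraic closure of the function field of the $\tau$-curve. The data specialize for all $\tau$ outside a countable set. By Theorem~\ref{main1} in case (I), all these degenerations have the same limit $\tilde\Phi(l)$, which is the realization of a PL datum. If $\tau_i$ converges, we approximate its limit by such $\tau$, and Step 1 gives (2).

Suppose $\im\tau_i\to\infty$. Let $q,t$ be local parameters at the two cusps. By \eqref{ratio} we are in case (II), once we verify \eqref{mass}. Write $[\sigma]=a(q,t)\varpi$. The function $a=(\sigma,e_1)$ is a single-valued period of an algebraic form, so it is meromorphic in $q$ and $t/q^C$. By the Fujiki relation,
\[
\int|\sigma^n|^2=c\,\bigl(|a|^2\im\tau\im\rho\bigr)^n.
\]
The normalization of $\sigma$ shows that $a(q,0)$ is not identically $0$ or $\infty$. Therefore $a(q,t)/a(q,0)\to1$ when $\log|q|=o(T)$. Since $\im\rho\sim cT$, this is \eqref{mass}. So (2) holds for such $l$.

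\step{4}{Arbitrary $l$}
The points of Step 3 are dense in $\mathbb H_p$. The distance between $\Pi_{\tau,\rho}\oplus l$ and $\Pi_{\tau,\rho}\oplus l'$ depends only on the distance between $l$ and $l'$. By Steps 1--3, $\tilde\Phi$ extends continuously to $\mathbb H_p$, and (2) holds for all $l$. It remains to identify $\tilde\Phi(l)$ with the realization of a PL datum. If $\Lambda_0$ has rank one there is nothing to prove.

Otherwise $b_2\ge6$. Primitive MBM classes then have bounded square \cite{AV17}, so their walls are locally finite. Choose a rational polyhedral cone $\mathcal K$ of full dimension in the positive cone of $\Lambda_0$, which contains a generator of $l$ and whose interior meets no wall. Fix a very general $\tau$. The classes in $\inte\mathcal K$ are ample on one and the same family $X$.

Take a $\Q$-factorial minimal model with irreducible central fibre corresponding to a point of $\Sk^\circ$. By the finiteness of ample models \cite{BCHM}, we may shrink $\mathcal K$, keeping $l$ in it, so that one irreducible model $\Y$ serves for all rational $l'\in\inte\mathcal K$. Represent $l'$ on $Y^\nu$ by an invariant divisor $\sum b_E(l')E$ depending linearly on $l'$.

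The polytope $P_{l'}$ is the convex hull of the weights at the fixed points, which are linear in $l'$. The function $V_{l'}$ is given by \eqref{divisor}. So as $l'\to l$, the polytopes $P_{l'}$ converge to a polytope $P_l$, and $V_{l'}$ converges uniformly to a function $V_l$, again given by \eqref{divisor}. By \eqref{DH} and $l^{2n}>0$, the polytope $P_l$ has nonempty interior, on which $V_l$ is positive definite. As a limit of Hessians, $V_l$ is a Hessian. By Lemma~\ref{cubic}, $(P_l,V_l)$ is a PL datum.

On a fixed rational polytope $P'\subset\inte P_l$, the distances $d_{P'}$ for $V_{l'}$ converge uniformly to that for $V_l$. The latter decreases to $d_{P_l}$ as $P'$ exhausts the interior. Together with \eqref{inner}, whose constant does not depend on $l'$, this shows that $d_{P_{l'}}\to d_{P_l}$ in measure. Hence $\tilde\Phi(l)$ is the realization of $(P_l,V_l)$.

\step{5}{McLean metrics}
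Choose the sign of $e_1$ so that it is nef, and fix a K\"ahler class $\kappa_i$ on $X_i$. As $s\to0$, the Ricci-flat metrics in the classes $e_1+s\kappa_i$ converge to the base with its McLean metric \cite{TZ}. Their normalized volume form is independent of $s$, and it pushes forward to the normalized McLean volume.

Let $\Pi_{i,s}$ be their periods. The components of $e_1$ and $e_2$ along the unit vector in the direction $e_1+s\kappa_i$ are $O(\sqrt s)$. Moreover $\Pi_{i,s}\cap p^\perp=\langle\operatorname{Re}\sigma_i,\im\sigma_i\rangle\cap p^\perp$. So $\Pi_{i,s_i}\to l$ when $s_i\to0$ fast enough, and (3) follows from (2).
\end{proof}

\section{Explicit description and an example}

For $n=1$ the limit is always an interval, and $l$ is visible only in the measure. For $n=2$ the metric itself can vary with $l$.

\begin{Ex}[Generalized Kummer varieties]
Let $n\ge2$. Let $X_t$ be the generalized Kummer variety of dimension $2n$ of $E\times\C^*/t^\Z$, where $E$ is an elliptic curve with flat coordinate $\zeta$. Let $h$ come from a product polarization of degrees $a$ and $b$ on the two factors, and let $2\delta$ be the exceptional divisor. Take $L=h-\epsilon\delta$ with a small rational $\epsilon>0$. We claim that, up to a constant factor in $V$,
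\begin{align*}
P&=\Bigl\{z_0\le\dots\le z_n\le z_0+b,\ \sum z_i=0\Bigr\},\\
V&=a\sum_idz_i^2-\sum_{i<j}\sum_{r\in\Z}\bigl(\epsilon-|z_i-z_j+rb|\bigr)_+(dz_i-dz_j)^2.
\end{align*}

Denote the right-hand sides by $P_0$ and $V_0$. Here $A$ is the kernel of the sum $E^{n+1}\to E$, and $\sigma=\sum d\log w_i\wedge d\zeta_i$ with $\prod w_i=1$. For divisible $m$, the sections of $mL$ are theta series $\sum_kc_k(\zeta,t)w^k$. They are invariant under the affine Weyl group, and they vanish to order $m\epsilon$ along each locus $\{\zeta_i=\zeta_j,\ w_i/w_j=t^r\}$. The section ring of $Y$ consists of their leading terms at a general rational point $x$ of the alcove $x_0<\dots<x_n<x_0+1$.

Suppose a section has a single leading term, of weight $k$. By the symmetry, $k/m\in P_0$. Let $e$ be the order of this term along $\zeta_i=\zeta_j$. Keep the terms with weights in $k+\Z\alpha$, where $w^\alpha=w_i/w_j$, and take the coefficient of $(\zeta_i-\zeta_j)^e$. We get a Laurent series in $w_i/w_j$ with a zero of order at least $m\epsilon-e$ at $t^r$. Its leading exponents at $x$ and at the mirror image of $x$ differ by $|k_i-k_j+rmb|$, and this is the number of its zeros between the two radii. So $e\ge m\epsilon-|k_i-k_j+rmb|$. Hence $P\subset P_0$ and $V\le V_0$.

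The function $V_0$ is a positive definite Hessian invariant under the affine Weyl group. Its mean is $(a-(n+1)\epsilon^2/b)\sum dz_i^2$. So the corresponding gradient map sends $P_0$ onto the alcove of size $ab-(n+1)\epsilon^2=(L,L)/2$. Thus $\int_{P_0}\det V_0$ is proportional to $(L,L)^n$, as is $L^{2n}$. For $\epsilon=0$ the pair $(P_0,V_0)$ satisfies \eqref{DH}, by counting symmetric theta functions. So it satisfies \eqref{DH} for all small $\epsilon$, and this forces $(P,V)=(P_0,V_0)$.

Now let $n=2$, and put $u=z_1-z_0$, $v=z_2-z_1$ and $c=a/3-\epsilon$. Near the vertex $z=0$ the limit metric is
\[
(c+u)\,du^2+(c+v)\,dv^2+(c+u+v)(du+dv)^2.
\]
Its Gaussian curvature has absolute value $c/(4(\det V)^2)\neq0$, with the determinant taken in the coordinates $u,v$. As $\epsilon\to0$, the limits converge to a flat triangle. So $\tilde\Phi$ is not constant on $\mathbb H_p$ even when the measures are forgotten. In contrast to the K3 case \cite{OT}, the stratum cannot be contracted to a point without losing Gromov--Hausdorff continuity.
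\end{Ex}

\end{document}
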